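\documentclass[10pt, leqno]{article}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb, enumitem, titlesec}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lf}{\mathcal{L}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\titleformat{\section}[block]{\scshape\filcenter}{\thesection.}{3pt}{}

\title{\large{\textbf{MEAN CURVATURE FLOW IN HIGHER CODIMENSION AND THE ENTROPY OF KNOTTED TWO-SPHERES}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Colding--Minicozzi entropy detects ribbon knots. The infimum of the entropy over the isotopy class of an embedded two-sphere in $\R^4$ equals $4/e$ for the unknot, equals $\sqrt{2\pi/e}$ for every nontrivial ribbon knot, and is at least $25/16$ for every other knot. The proof uses the mean curvature flow through singularities, with no curvature pinching and no genericity assumption. For a two-sphere in $\R^N$ with entropy less than $25/16$, we prove that every nonflat blow-up limit, at every singular time, is a codimension one sphere, cylinder, bowl, or oval.
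\end{abstract}

\section{Introduction}

The purpose of this paper is to characterize ribbon two-knots by a geometric inequality. A \textit{two-knot} is a smoothly embedded two-sphere $K \subset \R^4$. It is \textit{ribbon} if it can be built from a trivial link of two-spheres by joining the components with tubes. The tubes may link the spheres, and many ribbon knots are nontrivial. For instance, the spun trefoil is ribbon, while the two-twist-spun trefoil is not; see \cite{Coc83, Kam17}. Following Colding and Minicozzi \cite{CM12}, the Gaussian area and the entropy of a surface $M \subset \R^N$ are
\[
F(M) = \frac{1}{4\pi}\int_M e^{-|x|^2/4}, \qquad \lambda(M) = \sup_{a > 0,\ x_0 \in \R^N} F(aM + x_0).
\]
A round sphere has entropy $4/e \approx 1.4715$, and a round cylinder has entropy $\sqrt{2\pi/e} \approx 1.5203$. Write $\lambda_*(K)$ for the infimum of $\lambda$ over the smooth isotopy class of $K$. We prove:

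\begin{theorem}\label{main}
Let $K \subset \R^4$ be a two-knot.
\begin{enumerate}
\item[(1)] If $K$ is unknotted, then $\lambda_*(K) = 4/e$.
\item[(2)] If $K$ is a nontrivial ribbon knot, then $\lambda_*(K) = \sqrt{2\pi/e}$, and the infimum is not attained.
\item[(3)] If $K$ is not ribbon, then $\lambda_*(K) \geq 25/16 = 1.5625$.
\end{enumerate}
\end{theorem}

The theorem contains a sharp analogue for two-knots of the F\'ary--Milnor theorem \cite{Far49, Mil50}, and it identifies all the knots at the threshold.

\begin{corollary}
Every knotted two-sphere in $\R^4$ has entropy greater than $\sqrt{2\pi/e}$. A nontrivial knot has representatives whose entropy approaches this bound if and only if it is ribbon.
\end{corollary}

For hypersurfaces, the relation between entropy and topology has been studied extensively. Bernstein and Wang showed that round spheres minimize entropy among closed hypersurfaces of dimension at most six \cite{BW16}, and that closed surfaces in $\R^3$ with at most the entropy of the cylinder are spheres \cite{BW17}. Low entropy Schoenflies theorems in $\R^4$ were proved in \cite{BW22} and \cite{CCMS24}. These arguments use one-sided perturbations and the comparison principle, neither of which is available in codimension two.

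In higher codimension, control of singularities has mostly come from the pinching condition $|A|^2 < c\,|H|^2$ of Andrews and Baker \cite{AB10}. For $n$-dimensional solutions with $n \geq 5$ and a suitable $c = c(n)$, Naff \cite{Naf23} showed that the blow-up limits at the first singular time are codimension one spheres, cylinders, and bowls. Lynch and Nguyen \cite{LN20} constructed a flow with surgery in this setting. Some hypothesis is needed for such a classification: in $\R^4$ there is even a stable shrinking M\"obius band \cite{BLZ26}. Pinching, however, cannot see knotted surfaces, since the surfaces that satisfy the condition of \cite{AB10} all contract to round points. We replace it by an entropy bound and a topological assumption, and we treat all singular times. The terminology in the next statement is recalled in Section 2.

\begin{theorem}\label{flow}
Let $K \subset \R^N$, $N \geq 4$, be an embedded two-sphere with $\lambda(K) < 25/16$. Let $\M$ be any unit-regular, cyclic, integral Brakke flow starting from $K$. Then:
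\begin{enumerate}
\item[(1)] Every tangent flow of $\M$ is a multiplicity one plane, round sphere, or round cylinder.
\item[(2)] Every nonempty limit flow lies in a three-dimensional affine subspace, and is a static plane, a shrinking round sphere, a shrinking round cylinder, a translating bowl, or an ancient oval.
\item[(3)] At almost every time, the flow is a smooth union of embedded two-spheres.
\item[(4)] If $N = 4$, then $K$ is ribbon.
\end{enumerate}
\end{theorem}

The elliptic input is a gap theorem for shrinkers, that is, for solutions of $H = -x^\perp/2$. We say a surface has \textit{genus zero} if each of its compact connected subdomains embeds in $S^2$.

\begin{theorem}\label{shrinkers}
A properly embedded shrinker of genus zero in $\R^N$ with entropy at most $25/16$ is a plane, a round sphere, or a round cylinder.
\end{theorem}

In $\R^3$ this holds without any entropy bound, by a theorem of Brendle \cite{Bre16} which we will use. In arbitrary codimension, S.~Wang \cite{Wan26} recently proved that closed shrinking two-spheres with entropy at most $4/e + \varepsilon$ are round. The idea of playing an eigenvalue multiplicity bound against a spectral upper bound comes from his paper, where the upper bound concerns the heat trace. To reach any nontrivial knot, one has to pass the entropy of the cylinder and to allow noncompact shrinkers. We do not expect the constant $25/16$ to be optimal. It is natural to guess that all three theorems hold for entropy less than $2$, but we do not prove this.

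Theorem \ref{main} follows from Theorem \ref{flow}, which gives the lower bounds, and from a construction of ribbon knots as thin tubes of slowly varying radius, which gives the upper bound.

We now describe the proofs. The coordinate functions of a shrinker are eigenfunctions of the drift Laplacian with eigenvalue $\frac12$. If the shrinker has genus zero and does not lie in $\R^3$, a nodal argument shows that at least seven eigenvalues are at most $\frac12$. This argument works on $S^2$. In the noncompact case we transplant the eigenvalue problem to $S^2$, which requires no information about the ends. A Lieb--Thirring inequality then bounds the Gaussian area from below.

To apply Theorem \ref{shrinkers} after the first singular time, we must know that the genus has not increased. We therefore prove the analytic and the topological parts of Theorem \ref{flow} together. As long as all tangent flows are round, regions of high curvature are modeled on convex surfaces in $\R^3$. We cut each time slice along its small necks and follow the thick pieces in time. The decomposition is in the spirit of \cite{HS09, Naf23}, but the cuts are purely topological, and the flow is never restarted.

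Section 2 contains background on Brakke flows and ribbon links, and classifies the limit flows at a round singularity. Theorem \ref{shrinkers} is proved in Section 3. The neck and cap decomposition is carried out in Section 4. Theorems \ref{flow} and \ref{main} are proved in Section 5. The Appendix contains the transplantation argument used in Proposition \ref{seven}.

\section{Preliminaries}

All flows in this paper are two-dimensional, and $H$ is the mean curvature vector. An integral Brakke flow $\M = \{\mu_t\}$ is \textit{unit-regular} if it is smooth in a spacetime neighborhood of each point of Gaussian density one. It is \textit{cyclic} if almost every time slice has zero boundary mod 2. A flow \textit{starts from} a closed surface $K$ if it agrees with the smooth flow of $K$ for a short time. Unit-regular cyclic flows starting from $K$ exist in any codimension by elliptic regularization \cite{Ilm94, Whi09, SW20}. They become extinct in finite time, and by Huisken's monotonicity formula \cite{Hui90} their entropy is at most $\lambda(K)$.

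\begin{definition}
A flow satisfies $(\ast)$ if it is a unit-regular, cyclic, integral Brakke flow in $\R^N$ with entropy at most $25/16$.
\end{definition}

We write $\M_{X,r}$ for the flow obtained by moving the spacetime point $X$ to the origin and rescaling parabolically by $r^{-1}$. A \textit{limit flow at $X$} is a limit of $\M_{X_j,r_j}$ with $X_j \to X$ and $r_j \to 0$. We use the following standard facts \cite{Ilm94, Whi97, Whi05, Whi09, SW20}.
\begin{enumerate}
\item[$\bullet$] Any sequence of flows satisfying $(\ast)$ subconverges to a flow satisfying $(\ast)$. Limits of points of the supports lie in the support of the limit, and the convergence is smooth near regular points of the limit.
\item[$\bullet$] Tangent flows, including tangent flows at $-\infty$, are self-similar for $t < 0$. The entropy of an ancient flow equals that of its tangent flows at $-\infty$.
\end{enumerate}

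\begin{lemma}\label{smooth}
If a nonempty flow satisfying $(\ast)$ is self-similar for $t<0$, then its slice at $t = -1$ is a smooth, connected, properly embedded shrinker with multiplicity one.
\end{lemma}
\begin{proof}
The slice is stationary for the Gaussian metric. Its iterated tangent cones are slices of static flows satisfying $(\ast)$, so they are cyclic and have density less than $2$. A cone that splits off a line consists of an even number of half-planes, counted with multiplicity. This number is less than four, so the cone is a plane. By Allard's theorem, the link of any tangent cone is then a disjoint union of great circles, and the density bound allows only one. A second application of Allard's theorem gives smoothness. Each component has Gaussian area at least $1$, so there is only one.
\end{proof}

We call a shrinker \textit{round} if it is a plane, a round sphere, or a round cylinder. A spacetime point is \textit{tame} if all tangent flows there are round. Let $\E$ be the set of self-similar flows on $t < 0$ that satisfy $(\ast)$ and are nonempty and not round. Then $\E$ is compact. Indeed, a sequence in $\E$ subconverges smoothly by Lemma \ref{smooth}. The limit is not a plane, by local regularity. It is not a sphere or cylinder either, by the rigidity theorem of Colding and Minicozzi \cite{CM20}: in any codimension, a shrinker of finite entropy that is sufficiently $C^{2,\alpha}$-close to a round sphere or cylinder on a large ball is congruent to it.

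A \textit{model flow} is a static plane, shrinking round sphere, shrinking round cylinder, translating bowl, or ancient oval, contained in a three-dimensional affine subspace. Choi, Haslhofer, and Hershkovits \cite{CHH22} proved that every nonempty ancient unit-regular cyclic integral Brakke flow in $\R^3$ with entropy at most $\sqrt{2\pi/e}$ is a model flow. The next lemma is a version for Brakke flows of the codimension theorem of \cite{CM20}. We include a proof, which follows their idea of counting caloric functions.

\begin{lemma}\label{planar}
Suppose $\M$ is nonempty, ancient, and satisfies $(\ast)$. If all of its tangent flows at $-\infty$ are round, then $\M$ is a model flow.
\end{lemma}
\begin{proof}
The entropy of $\M$ is at most $\sqrt{2\pi/e}$. By \cite{CHH22}, and since we may translate in time, it is enough to show that the part of $\M$ with $t \leq 0$ lies in a three-dimensional affine subspace. If it does not, we can find linear functions $\ell_1, \dots, \ell_4$ such that $1, \ell_1, \dots, \ell_4$ are linearly independent with respect to $d\mu_t\,dt$ on $t \leq 0$. On their span, consider
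\[
J_R(u,v) = R^{-4}\int_{-R^2}^0\int_{B_R} uv \, d\mu_t\, dt, \qquad D(R) = \det J_R.
\]
For large $R$ we have $0 < D(R) \leq CR^8$. Let $R_j$ maximize $R^{-9}D(R)$ among dyadic $R \geq 2^j$. Then
\begin{equation}\label{growth}
D(2^kR_j) \leq 2^{9k}D(R_j) \quad \text{for all } k \geq 0.
\end{equation}
Choose a $J_{R_j}$-orthonormal basis $u_{j,1}, \dots, u_{j,5}$. Since $R^4J_R$ is nondecreasing, the eigenvalues of $J_{2^kR_j}$ in this basis are at least $2^{-4k}$. By \eqref{growth}, they are at most $2^{25k}$.

Affine functions satisfy the mean value inequality
\[
u(x_0)^2 \leq Cr^{-4}\int_{t_0-r^2}^{t_0}\int_{B_r(x_0)} u^2\, d\mu_t\,dt
\]
at each point $(x_0,t_0)$ of the support. As in \cite{Eck04}, this follows from the weighted monotonicity formula for $u^2\varphi^2$, with $\varphi$ a cutoff function, and so it holds for Brakke flows. Thus, on the rescaled flows $\M_{0,R_j}$, the functions $u_{j,i}$ satisfy a uniform polynomial bound for $t \leq 0$. They solve the heat equation on the regular part. Along a subsequence, the flows converge smoothly for $t<0$ to a round shrinking flow, and the $u_{j,i}$ converge to caloric functions $v_1, \dots, v_5$ of polynomial growth. The Gram matrices also converge, because of the uniform bound. So the Gram determinant of the $v_i$ satisfies $D_\infty(1) = 1$ and $D_\infty(2^k) \leq 2^{9k}$.

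By separation of variables, each $v_i$ is a finite sum of parabolically homogeneous solutions. These are the caloric polynomials on the plane, the functions $(-t)^{k(k+1)/4}Y_k$ on the sphere, and the functions $(-t)^{m^2/2}e^{im\theta}p(y,t)$ on the cylinder. Here $Y_k$ is a spherical harmonic and $p$ is a homogeneous caloric polynomial. In each case the degrees are nonnegative integers, only constants have degree zero, and the solutions of degree one form a space of dimension at most three. The span of the $v_i$ therefore has a basis with linearly independent leading terms whose degrees add up to at least $0+1+1+1+2 = 5$. Hence $D_\infty(R) \geq cR^{10}$ for large $R$, which is a contradiction.
\end{proof}

\begin{proposition}\label{tame}
Suppose $\M$ satisfies $(\ast)$ and $X$ is tame. Then every nonempty limit flow at $X$ is a model flow, and every point of the support near $X$ is tame.
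\end{proposition}
\begin{proof}
Identify a flow with the measure $d\mu_t\,dt$ on $t < 0$, and fix a metric $d$ for weak convergence. By \cite{CHH22}, the model flows together with the empty flow form a closed set. Its distance from the compact set $\E$ is greater than $2\eta$ for some $\eta > 0$. Since $X$ is tame, there is $r_0>0$ with $d(\M_{X,r}, \E) > \eta$ for all $r \leq r_0$.

We claim that no limit flow at $X$ belongs to $\E$. Suppose instead that $\M_{X_j,r_j}$ converges to an element of $\E$. Let $s_j$ be the largest $r \leq r_0$ with $d(\M_{X_j,r},\E) \leq \eta$. By continuity, $s_j \to 0$. A subsequential limit $\M'$ of $\M_{X_j,s_j}$ satisfies $d(\M',\E) \leq \eta$, and $d(\M'_{0,r},\E) \geq \eta$ for all $r \geq 1$. By the first inequality, $\M'$ is neither empty nor a model flow. By the second, its tangent flows at $-\infty$ are round. This contradicts Lemma \ref{planar} and proves the claim.

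A tangent flow at $-\infty$ of a limit flow at $X$ is again a limit flow at $X$. So the first assertion follows from the claim and Lemma \ref{planar}. If points that are not tame converged to $X$, then a diagonal argument and the compactness of $\E$ would contradict the claim.
\end{proof}

Finally, we recall some knot theory; see \cite{Kam17}. By a \textit{link} we mean a closed embedded surface in $\R^4$, possibly empty. A component is a \textit{split unknot} if it bounds an embedded three-ball disjoint from the other components. A link is \textit{trivial} if its components bound disjoint three-balls. A \textit{$1$-handle} on a link $L$ is an embedded copy of $B^2\times[0,1]$ that meets $L$ exactly in $B^2\times\{0,1\}$. Attaching the handle means replacing these two disks by $\partial B^2\times[0,1]$. If $L$ is oriented and the handle respects the orientation, the isotopy class of the result depends only on the core $\{0\}\times[0,1]$. A link is \textit{ribbon} if it is obtained from a trivial link by attaching disjoint $1$-handles.

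\begin{lemma}\label{ribbon}
Ribbon links remain ribbon after deleting components, adding a split unknot, or attaching a $1$-handle.
\end{lemma}
\begin{proof}
To delete a component, delete its spheres and handles. A split unknot can be shrunk and moved away from all the handles. For a new handle, slide its feet off the old tubes. Next, push each point where its core crosses an old solid handle along that handle and out through one end. These are isotopies of the core in the complement of the link. After it is made thin, the new handle is disjoint from the old ones.
\end{proof}

\section{Shrinkers of Genus Zero}

In this section, $\Sigma \subset \R^N$ is a connected, properly embedded shrinker of genus zero and finite entropy. Let $f = |x|^2/4$ and $\Lf = \Delta - \langle \nabla f, \nabla\,\cdot\,\rangle$. The shrinker equation gives
\begin{equation}\label{identities}
|\nabla f|^2 = f - |H|^2, \qquad \Delta f = 1 - |H|^2, \qquad -\Lf x = \tfrac12 x, \qquad -\Lf(f-1) = f-1.
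\end{equation}
Multiplication by $e^{-f/2}$ identifies $-\Lf + \frac12$, acting on $L^2(e^{-f})$, with the operator
\begin{equation}\label{schrodinger}
T = -\Delta + \tfrac14|H|^2 + \tfrac14 f
\end{equation}
acting on $L^2$. The spectrum is discrete because $f$ is proper. Since $\Sigma$ is complete, $C^\infty_c(\Sigma)$ is a core, and since $\Sigma$ has quadratic area growth, polynomials lie in the form domain of $\Lf$. We will study the quadratic form
\[
q_\Sigma(u) = \int_\Sigma \big(|\nabla u|^2 - \tfrac12u^2\big)e^{-f}.
\]

On $S^2$, the following lemma is a case of the multiplicity bounds of \cite{Che76} and \cite{HHN99}. We give the proof because part of it is also needed on $\Sigma$.

\begin{lemma}\label{nodal}
Let $q$ be either $q_\Sigma$, or a form $\int a(du,du) + Vu^2$ on $S^2$ with smooth coefficients and $a$ positive definite. Suppose $q$ has at most two negative eigenvalues. Then its kernel $E$ has dimension at most four. If the surface is $S^2$, then $\dim E \leq 3$.
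\end{lemma}
\begin{proof}
A nonzero $u \in E$ has at most three nodal domains. Otherwise, some nonzero combination of the restrictions of $u$ to three of them is orthogonal to the negative eigenspaces. The form $q$ vanishes on this combination, so it lies in $E$. It vanishes on a fourth domain, contrary to unique continuation.

For a point $p$, let $E_p = \{u \in E : u(p) = 0,\ du(p) = 0\}$. If $u \in E_p$ vanishes to order exactly $k \geq 2$, then $2k$ sectors of alternating sign meet at $p$. For one of the two signs, there is only one nodal domain, and it joins all $k$ sectors of that sign. By the Jordan curve theorem, the $k$ sectors of the other sign lie in distinct domains. Hence $k = 2$, and exactly one of the two pairs of opposite sectors is joined.

In particular, the Hessian at $p$ embeds $E_p$ in the two-dimensional space of trace-free forms. Suppose $\dim E_p = 2$. On the connected set $E_p\setminus\{0\}$, it is an open condition that the positive sectors are joined, and likewise for the negative sectors. These conditions are complementary, and $u \mapsto -u$ exchanges them. This is impossible. So $\dim E_p \leq 1$, and $\dim E \leq 4$.

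If $\dim E = 4$, then the spaces $E_p$ form a line bundle. Over $S^2$ this bundle has a nowhere vanishing section $p \mapsto u_p$. The positive eigendirection of the Hessian of $u_p$ at $p$ is then a continuous line field on $S^2$, which cannot exist.
\end{proof}

\begin{proposition}\label{seven}
If $\Sigma$ is not contained in a three-dimensional linear subspace, then $-\Lf$ has at least seven eigenvalues in $[0,\frac12]$, counted with multiplicity.
\end{proposition}
\begin{proof}
By \eqref{identities}, the kernel of $q_\Sigma$ has dimension at least four. So we must show that $q_\Sigma$ has at least three negative eigenvalues. Suppose it has at most two. By Lemma \ref{nodal}, $\Sigma$ is noncompact, it spans a copy of $\R^4$, and the kernel consists exactly of the linear functions. In this situation, Lemma \ref{transplant} in the Appendix produces a form on $S^2$ with at most two negative eigenvalues and a four-dimensional kernel. This contradicts Lemma \ref{nodal}.
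\end{proof}

Next we prove a Lieb--Thirring inequality with the semiclassical constant. The method is that of Harrell and Stubbe \cite{HaS97, Stu10}; the commutator identities on submanifolds appear in \cite{EHI09}. It applies here because the coefficient of $|H|^2$ in \eqref{schrodinger} is exactly the one that the commutators require.

\begin{proposition}\label{LT}
The eigenvalues $E_j$ of $T$ satisfy, for every $Z > 0$,
\[
\sum_j (Z - E_j)_+^2 \leq \frac{1}{12\pi}\int_\Sigma \Big(Z - \frac f4\Big)_+^3.
\]
\end{proposition}
\begin{proof}
By exhaustion, it is enough to prove this for the Dirichlet eigenvalues of a smooth compact domain. For $\alpha > 0$, let $T_\alpha = \alpha(-\Delta + \frac14|H|^2) + \frac14 f$, with eigenvalues $E_j(\alpha)$ and orthonormal eigenfunctions $u_j$. For a smooth function $G$, put $G_{jk} = \langle Gu_j,u_k\rangle$. Then
\begin{align*}
&\sum_{E_j<Z}\Big((Z-E_j)^2\,\langle [T_\alpha,G]u_j, Gu_j\rangle - (Z-E_j)\,\|[T_\alpha,G]u_j\|^2\Big)\\
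&\qquad = \sum_{E_j<Z}\sum_k (Z-E_j)(Z-E_k)(E_k-E_j)\,G_{jk}^2 \leq 0.
\end{align*}
Indeed, the terms with $E_k < Z$ cancel by antisymmetry, and the others are nonpositive.

We sum this inequality over the coordinate functions $G = x_1, \dots, x_N$. We have $\sum_i|\nabla x_i|^2 = 2$ and $[T_\alpha,x]u = -\alpha(2\nabla u + uH)$, where $\nabla u$ is orthogonal to $H$. Therefore
\[
\sum_i\langle [T_\alpha,x_i]u_j,x_iu_j\rangle = 2\alpha, \qquad \sum_i\|[T_\alpha,x_i]u_j\|^2 = 4\alpha^2\int\Big(|\nabla u_j|^2 + \tfrac14|H|^2u_j^2\Big).
\]
For almost every $\alpha$, the last integral is $E_j'(\alpha)$. So the locally Lipschitz function $S(\alpha) = \sum_j(Z-E_j(\alpha))_+^2$ satisfies $2\alpha S \leq -2\alpha^2S'$. In other words, $\alpha S(\alpha)$ is nonincreasing. By Weyl's law,
\[
S(1) \leq \lim_{\alpha\to0}\alpha S(\alpha) = \frac{1}{4\pi^2}\int\!\!\int_{\R^2}\Big(Z - \frac f4 - |\xi|^2\Big)_+^2\,d\xi = \frac{1}{12\pi}\int\Big(Z-\frac f4\Big)_+^3. \qedhere
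\]
\end{proof}

We will take $Z = 2$. The next lemma compares the resulting integral with the Gaussian area.

\begin{lemma}\label{radial}
We have $\int_\Sigma(8-f)_+^3 \leq 1044\int_\Sigma e^{-f}$.
\end{lemma}
\begin{proof}
For $s \geq 0$, let $y = (8-s)_+$ and $P(s) = e^s(20 + \frac14y^4)$. Then $P(0) = 1044$, $P'(0) = 532$, and
\[
P''(s) = e^s\big(20 + \tfrac14y^4 - 2y^3 + 3y^2\big).
\]
The expression in parentheses is smallest at $y = 3+\sqrt3$, where it equals $11 - 6\sqrt3 > 0$. So $P$ is convex, and $m(s) = (P(s)-P(0))/s$ is positive and increasing. The function $g = -e^{-s}m$ then satisfies
\[
g < 0, \qquad g + g' = -e^{-s}m' \leq 0, \qquad (sg)' = (8-s)_+^3 - 1044\,e^{-s}.
\]
By \eqref{identities},
\[
\mathrm{div}\big(g(f)\nabla f\big) = g + fg' - |H|^2(g+g') \geq (8-f)_+^3 - 1044\,e^{-f}.
\]
Integrate over $\{f \leq R\}$, where $R$ is a regular value of $f$. The boundary term is nonpositive because $g<0$. Now let $R\to\infty$.
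\end{proof}

\begin{proof}[Proof of Theorem \ref{shrinkers}]
The shrinker $\Sigma$ is connected because its entropy is less than $2$. Suppose it is not contained in a three-dimensional linear subspace. By Proposition \ref{seven}, $T$ has the eigenvalue $\frac12$ and six further eigenvalues that are at most $1$. If $f \not\equiv 1$, then $\frac32$ is also an eigenvalue, by \eqref{identities}. In this case, Proposition \ref{LT} and Lemma \ref{radial} give
\[
\frac94 + 6 + \frac14 \leq \frac{1}{768\pi}\int_\Sigma(8-f)_+^3 \leq \frac{87}{16}F(\Sigma).
\]
Thus $F(\Sigma) \geq \frac{136}{87} > \frac{25}{16}$. If $f \equiv 1$, then Proposition \ref{LT} gives $\frac94 + 6 \leq \frac{343e}{192}F(\Sigma)$, so $F(\Sigma) > 1.69$. Both conclusions contradict the entropy bound.

Hence $\Sigma$ lies in a copy of $\R^3$. Brendle's theorem \cite{Bre16} states that a properly embedded shrinker in $\R^3$, on which any two loops have even intersection number, is round.
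\end{proof}

\section{Neck and Cap Decomposition}

In this section, $\M$ satisfies $(\ast)$ and starts from an embedded two-sphere $K \subset \R^N$, $N \geq 4$. Let $M_t$ be the slice of its spacetime support at time $t$. A time is \textit{regular} if there are no singular points at that time. Fix $t_0>0$ before the first singular time. We also fix a regular time $T > t_0$, and we assume that \textit{all points of the support with $0 < t \leq T$ are tame}. By White's stratification theorem \cite{Whi97}, the tame singular points form a set of parabolic Hausdorff dimension at most one. Hence almost every time in $[t_0,T]$ is regular.

For $X = (p,t)$ with $p \in M_t$ and $t \in [t_0,T]$, let $R(X)$ be the regularity scale. This is the supremum of all $r \leq \frac12\sqrt{t_0}$ such that the flow is smooth in $B_r(p)\times(t-r^2,t+r^2)$, with $|A| \leq r^{-1}$ there.

\begin{lemma}\label{convex}
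Let $X_j = (p_j,t_j)$ be regular points with $t_j \in [t_0,T]$ and $R(X_j)\to0$. Along a subsequence, $R(X_j)^{-1}(M_{t_j}-p_j)$ converges smoothly on compact sets, with multiplicity one, to a smooth time slice of a nonflat model flow. In particular, there is $c>0$ such that $R \geq c\min\{1,|H|^{-1}\}$ at all regular points with $t \in [t_0,T]$.
\end{lemma}
\begin{proof}
By Proposition \ref{tame}, the flows $\M_{X_j,R(X_j)}$ subconverge to a model flow. The limit is smooth near the spacetime origin, so time $0$ precedes its extinction time. It is not a plane, since smooth convergence would then contradict the definition of $R(X_j)$. The last assertion holds because $H$ never vanishes on a nonflat model flow.
\end{proof}

\begin{definition}
A point $p \in M_t$ with $H(p) \neq 0$ is the center of a \textit{$\delta$-neck}, of radius $\rho_p = |H(p)|^{-1}$, if $M_t\cap B(p,\rho_p/\delta)$ is a normal graph, with scale invariant $C^{10}$-norm less than $\delta$, over a domain in a round cylinder of radius $\rho_p$ through $p$.
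\end{definition}

We often identify a neck with its center. On a shrinking cylinder, the radius satisfies $\rho' = -1/\rho$. So we can fix $\varepsilon \in (0,10^{-3})$ such that
\begin{equation}\label{shrinks}
\frac{d}{dt}\rho_p \leq -\frac{1}{2\rho_p}
\end{equation}
whenever $p$ moves with velocity $H$ and is the center of a $2\varepsilon$-neck. We also take $\varepsilon$ so small that the curvatures of such a neck are within one percent of those of the cylinder.

Let $y$ be the axial coordinate of a neck, with $y(p)=0$. To \textit{cut} the neck, we remove the annulus $|y|<\rho_p$, fill in its two boundary circles with disks that are $C^1$-close to the flat cross-sections, and round the corners. This takes place in $B(p,3\rho_p)$ and is well defined up to isotopy. It is undone by attaching a $1$-handle.

\begin{definition}
Let $t$ be a regular time and $r>0$. An \textit{$r$-system} is a finite set $\N \subset M_t$ of centers of $2\varepsilon$-necks of radius at most $r$, such that
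\begin{equation}\label{separated}
|p-q| > 10(\rho_p+\rho_q) \quad\text{for distinct } p,q \in \N.
\end{equation}
The system is \textit{fine} if all of its necks are $\varepsilon$-necks. It is \textit{saturated} if no $\varepsilon$-neck of radius at most $r$ can be added without violating \eqref{separated}.
\end{definition}

Since $M_t$ is compact and smooth, every $r$-system can be made saturated by adding finitely many $\varepsilon$-necks. We write $M_t(\N)$ for the result of cutting all the necks of $\N$. The \textit{pieces} of $\N$ are the components of $M_t$ minus the annuli. They correspond to the components of $M_t(\N)$. We use the term split unknot in $\R^N$ with the same meaning as in $\R^4$.

\begin{theorem}\label{neck_cap}
There is $r_0>0$ with the following property. For each $r \leq r_0$ there is $\sigma>0$ such that, for every regular time $t \in [t_0,T]$ and every $r$-system $\N \subset M_t$:
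\begin{enumerate}
\item[(1)] If $p \in \N$ is not the center of an $\varepsilon$-neck, then $M_t(\N)$ is isotopic to the union of $M_t(\N\setminus\{p\})$ and a split unknot.
\item[(2)] If $\N$ is saturated, then every piece that contains a point with $R<\sigma$ corresponds to a split unknot in $M_t(\N)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Both parts are proved by contradiction, and we begin with an observation common to them. Consider systems $\N_j \subset M_{t_j}$ and points $X_j = (p_j,t_j)$ with $R(X_j)\to0$. By Lemma \ref{convex}, the rescaled surfaces subconverge to the boundary of a convex set $\Omega \subset \R^3$. On each compact subset of $\partial\Omega$, the mean curvature is bounded above and away from zero. By \eqref{separated}, only boundedly many annuli of $\N_j$ meet a given ball, and we may assume that they converge.

Each boundary circle of a limiting annulus is a closed curve in a transverse plane section of $\partial\Omega$. By convexity it is the whole section, and it bounds a planar disk in $\Omega$. Remove from $\Omega$ the slab between the two disks of each annulus. The remaining components are convex. For large $j$, a small isotopy identifies $M_{t_j}(\N_j)$, on any fixed ball, with the boundary of the union of these components. A compact component $B$ has positive distance from the others. So $\partial B$ corresponds to a split unknot.\\

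\textit{Step 1:} Suppose (1) fails for necks $p_j \in \N_j$ whose radii tend to zero. Then $R(X_j) \to 0$. The limit $\partial\Omega$ is not a cylinder, since otherwise $p_j$ would be the center of an $\varepsilon$-neck for large $j$. So $\partial\Omega$ is compact or a bowl, and $\Omega$ is bounded on at least one side of the slab belonging to $p_j$. Let $B$ be the component adjacent to the slab on that side. Then $\partial B$ corresponds to a split unknot.

If we do not cut at $p_j$, then the union of $B$ and the slab is a ball attached along a disk to the component on the other side. Pushing across this ball shows that $M_{t_j}(\N_j\setminus\{p_j\})$ is isotopic to $M_{t_j}(\N_j)$ with that unknot deleted. This contradiction gives $r_0$.\\

\textit{Step 2:} Fix $r \leq r_0$, and suppose (2) fails for pieces containing points $X_j$ with $R(X_j)\to0$. By the observation above, it is enough to show that these pieces remain bounded after rescaling. This is clear if $\partial\Omega$ is compact.

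Otherwise $\partial\Omega$ is a cylinder or a bowl. On each end, choose the center $q$ of an $\frac{\varepsilon}{2}$-neck with $|q| > 200\rho_q$. For large $j$, the corresponding point $q_j \in M_{t_j}$ is the center of an $\varepsilon$-neck of radius at most $r$. Since $\N_j$ is saturated, some $z_j \in \N_j$ satisfies $|z_j-q_j| \leq 10(\rho_{z_j}+\rho_{q_j})$. The center of the smaller of these two necks lies on the larger one. So their radii and axes nearly agree, and the annulus of $z_j$ goes once around the neck of $q_j$. It therefore separates $p_j$ from that end. Thus the pieces are bounded, which is a contradiction.
\end{proof}

We now follow the decomposition in time.

\begin{proposition}\label{topology}
The surface $M_T$ is a union of two-spheres. If $N=4$ and $M_T$ is ribbon, then $K$ is ribbon.
\end{proposition}
\begin{proof}
Fix $r \leq r_0$ so small that $|H| < 1/r$ on $M_T$, and let $\sigma$ be given by Theorem \ref{neck_cap}. We call a piece \textit{thick} if $R \geq \sigma$ on it. We call a regular time $t \in [t_0,T]$ \textit{good} if there is a fine $r$-system $\N \subset M_t$ such that:
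\begin{enumerate}
\item[(a)] $M_t(\N)$ is a union of two-spheres;
\item[(b)] if $N=4$ and $M_t(\N)$ is ribbon, then $K$ is ribbon.
\end{enumerate}
The time $t_0$ is good, with $\N = \emptyset$. The only $r$-system at time $T$ is empty. So it is enough to show that $T$ is good.

By Lemma \ref{convex}, $R$ has a positive lower bound on all necks of radius at least $\sigma/4$. By interior estimates, we can therefore choose $\tau>0$, independent of $t$, with the following two properties.
\begin{enumerate}
\item[$\bullet$] A point with $R \geq \sigma$ can be followed with velocity $H$ for time $\tau$, forward or backward within $[t_0,T]$, and $R \geq \sigma/2$ along the way.
\item[$\bullet$] The center of an $\varepsilon$-neck of radius $\rho \in [\sigma/4,r]$ remains the center of a $2\varepsilon$-neck for time $\tau$. During this time, the points of the neck move by less than $\varepsilon\rho$.
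\end{enumerate}
For the second property, note that no other part of the flow can enter the smaller ball of the $2\varepsilon$-neck in a short time, by comparison with shrinking spheres.

Let $t$ be good, and let $t' \leq T$ be a regular time with $t<t'\leq t+\tau$. We will show that $t'$ is good. Since regular times are dense, this proves the proposition.

Let $\N$ be a system at time $t$ as in the definition. Cutting further necks preserves (a), and it preserves (b) by Lemma \ref{ribbon}. So we may assume $\N$ is saturated. Follow the centers of those necks of $\N$ that have radius at least $\sigma/4$ up to time $t'$, and call the resulting set $\N'$. By \eqref{shrinks}, the radii decrease, and
\[
\frac{d}{dt}\Big(|p-q| - 10(\rho_p+\rho_q)\Big) \geq -\Big(\frac1{\rho_p}+\frac1{\rho_q}\Big) + 5\Big(\frac1{\rho_p}+\frac1{\rho_q}\Big) > 0.
\]
Hence $\N'$ is an $r$-system. Enlarge it to a saturated $r$-system $\N''$.\\

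\textit{Step 1: $\N''$ satisfies} (a). Pieces that are not thick give spheres, by Theorem \ref{neck_cap}(2). Consider a thick piece of $\N''$, and follow it back to time $t$. Its image lies in $\{R \geq \sigma/2\}$, so it misses the central circles $y=0$ of those necks of $\N$ whose radius is less than $\sigma/4$. It also misses the central circles of the other necks of $\N$, because those circles move into the annuli of $\N'$. By (a), each component of $M_t$ minus all these circles has genus zero. So the piece has genus zero, and it gives a sphere.\\

\textit{Step 2: $\N''$ satisfies} (b). Every neck adjacent to a thick piece of $\N$ has radius at least $\sigma/4$. Follow the thick pieces of $\N$ forward, and let their capping disks move with the necks. The resulting surfaces remain embedded and disjoint, because the necks remain separated $2\varepsilon$-necks. Thus the components of $M_t(\N)$ that come from thick pieces are together isotopic to a sublink of $M_{t'}(\N')$. The other components of $M_t(\N)$ are split unknots.

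Now suppose $M_{t'}(\N'')$ is ribbon, and apply Lemma \ref{ribbon} three times. Attaching handles shows that $M_{t'}(\N')$ is ribbon. Deleting components and then adding split unknots shows that $M_t(\N)$ is ribbon. Hence $K$ is ribbon.\\

Finally, delete from $\N''$, one at a time, the necks that are not $\varepsilon$-necks. By Theorem \ref{neck_cap}(1), this only removes split unknots, so (a) and (b) are preserved. The remaining system is fine, and $t'$ is good.
\end{proof}

\section{Ribbon Knots}

\begin{proof}[Proof of Theorem \ref{flow}]
The flow satisfies $(\ast)$ and has compact spacetime support. By Proposition \ref{tame}, the points that are not tame form a closed set. Suppose this set is nonempty, and let $X$ be a point of it with least time $T_*$. By Lemma \ref{smooth}, some tangent flow at $X$ is generated by a smooth shrinker $\Sigma$ that is not round.

Regular times are dense in $(0,T_*)$, and the convergence to the tangent flow is smooth for $t<0$. So each compact domain in $\Sigma$ embeds in $M_T$ for some regular time $T<T_*$. By Proposition \ref{topology}, $M_T$ is a union of spheres. Thus $\Sigma$ has genus zero, which contradicts Theorem \ref{shrinkers}.

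Hence all points are tame, which is (1). Part (2) follows from Proposition \ref{tame}. Part (3) follows from Proposition \ref{topology}, since almost every time is regular. For (4), apply Proposition \ref{topology} at a time $T$ after extinction, when $M_T$ is empty.
\end{proof}

It remains to show that ribbon knots have representatives of small entropy.

\begin{theorem}\label{construction}
If $K \subset \R^4$ is a ribbon two-knot, then $\lambda_*(K) \leq \sqrt{2\pi/e}$.
\end{theorem}
\begin{proof}
Write $K$ as a trivial link $S_0\cup\dots\cup S_m$ with handles attached, and orient the $S_i$ compatibly with $K$. Since $K$ is a sphere, the spheres and handles form a tree. Number the spheres so that the $i$th handle joins $S_i$ to the connected surface built from $S_0,\dots,S_{i-1}$. By sliding its foot along that surface, we may assume it joins $S_{i-1}$ to $S_i$.\\

\textit{Step 1: The representative.} Fix segments $I_0,\dots,I_m \subset \R^4$ of length $\pi$, at mutual distance at least $1$. For small $\delta>0$, consider around each $I_i$ the spindle of revolution with radius $\delta\sin s$, $0 \leq s \leq \pi$, inside a hyperplane. With their tips rounded, the spindles form a trivial link. So, after an ambient isotopy, they are the oriented spheres $S_i$. We may also assume that the core of the $i$th handle runs from the last tip of $S_{i-1}$ to the first tip of $S_i$, that it leaves both tips along their axes, and that it otherwise misses the segments.

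The segments and the cores together form an embedded curve $c = c_\delta$. We parametrize it by arclength and extend it by a short straight piece at each of its two ends. Choose orthonormal normal fields $e_1,e_2$ along $c$ that are constant near each $I_i$ and span the oriented cross-sections of the spindle there. For $\delta'$ much smaller than $\delta$, consider the surface $K_{\delta,\delta'}$ parametrized by
\[
c(s) + \rho(s)\big(\cos\theta\, e_1(s) + \sin\theta\, e_2(s)\big).
\]
We choose the radius function $\rho$ as follows.
\begin{enumerate}
\item[$\bullet$] On each $I_i$, it is positive and within $2\delta'$ of the radius of the spindle.
\item[$\bullet$] Along the cores, outside small straight neighborhoods of the $I_i$, it equals $\delta'$.
\item[$\bullet$] At each of the two ends, the surface closes up with a rescaled cap of the bowl, of radius at most $\delta'$. The cap extends from its tip to the circle where $|\rho'| = \delta$.
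\item[$\bullet$] Outside these two caps, $|\rho'| \leq 2\delta$.
\end{enumerate}
For small $\delta'$, this surface is embedded. It is obtained from the $S_i$ by attaching handles with the given cores, compatibly with the orientation. So it is isotopic to $K$.\\

\textit{Step 2: The entropy.} Let $\delta_j\to0$. We divide the surface into the thin tubes along the cores, where $\rho = \delta'$, and $m+1$ straight parts. Given $c_{\delta_j}$, first choose $\ell_j \in (0,\delta_j)$ and then $\delta_j'$ so small that $K_j = K_{\delta_j,\delta_j'}$ has the following properties:
\begin{enumerate}
\item[(i)] A ball of radius $j\ell_j$ that meets the thin tubes meets $K_j$ only over a single arc of $c$, on which $c'$, $e_1$, and $e_2$ vary by at most $1/j$.
\item[(ii)] In any ball of radius $a \geq \ell_j$, the thin tubes have area at most $a^2/j$.
\end{enumerate}
Each straight part has area at most $Ca\min\{a,\delta_j\}$ in any ball of radius $a$. Together with (i) and (ii), this bounds the area ratios of $K_j$ uniformly. So Gaussian areas pass to weak limits.

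Choose $x_j$ and $a_j$ such that $\tilde K_j = a_j^{-1}(K_j-x_j)$ satisfies $F(\tilde K_j) \geq \lambda(K_j) - 1/j$, and pass to a weak limit. If $a_j \geq \sqrt{\delta_j}$, the limit is zero. If $\ell_j \leq a_j < \sqrt{\delta_j}$, the thin tubes disappear by (ii), and at most one straight part remains at bounded distance. If $a_j<\ell_j$, then by (i) we see at most one strand, which becomes straight in the limit.

In every case, we are therefore taking a limit of single, asymptotically straight tubes, whose radius has slope at most $2\delta_j$ except on a cap of the bowl. The limit is zero, a plane, a round cylinder, or a bowl, with multiplicity one. The bowl has entropy $\sqrt{2\pi/e}$ \cite{Gua19}. Hence $\limsup_j\lambda(K_j) \leq \sqrt{2\pi/e}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (3) is Theorem \ref{flow}(4). Now let $K$ be a two-knot with $\lambda(K)<25/16$, and consider a singular point at the first singular time. By Theorem \ref{flow}, a tangent flow there is a round sphere or a round cylinder. By monotonicity, $\lambda(K) \geq 4/e$. The round sphere attains this value, which proves (1).

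If the tangent flow is a sphere, then the flow is a smooth isotopy from $K$ to a nearly round sphere, and $K$ is unknotted. So, if $K$ is knotted, the tangent flow is a cylinder and $\lambda(K) \geq \sqrt{2\pi/e}$. Equality in the monotonicity formula would force $K$ itself to be a cylinder, which is impossible. So the inequality is strict. Together with Theorem \ref{construction}, this proves (2).
\end{proof}

\section{Appendix}

Here we prove the transplantation lemma used in Proposition \ref{seven}. It is an application of the transversality method of Arnold and Colin de Verdi\`ere \cite{CdV88}. The point specific to shrinkers is that the transversality hypothesis always holds.

\begin{lemma}\label{transplant}
Let $\Sigma$ be as in Section 3. Suppose that $\Sigma$ is noncompact, that it spans $\R^4$, and that the kernel $E$ of $q_\Sigma$ consists of the linear functions. Then there is a form on $S^2$, of the kind in Lemma \ref{nodal}, with a four-dimensional kernel and with the same number of negative eigenvalues as $q_\Sigma$.
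\end{lemma}
\begin{proof}
To a compactly supported smooth symmetric tensor $h$ and function $V$ on $\Sigma$, associate the bilinear form
\[
b_{h,V}(u,v) = \int_\Sigma\big(h(du,dv) + Vuv\big)e^{-f}.
\]
We claim that every symmetric bilinear form on $E$ is the restriction of some $b_{h,V}$. If not, there is a nonzero symmetric form $B$ on $\R^4$ with $B(x,x)=0$ on $\Sigma$ and $B=0$ on each tangent plane. Differentiating the first identity, we see that $B$ vanishes on the span of $x$ and $T_x\Sigma$. Since $\Sigma$ is not a plane, $x^\perp \neq 0$ somewhere, so $B$ vanishes on a hyperplane. Hence $B(x,x)$ is a product of two nonzero linear functions. As $\Sigma$ is connected and real analytic, one of them vanishes on $\Sigma$. This is a contradiction, and the claim follows.

So we can choose perturbations $b_s$ of this type, linear in $s \in \R^{10}$, such that $s \mapsto b_s|_E$ is an isomorphism onto the symmetric forms on $E$. Let $q_s = q_\Sigma + b_s$. Fix $\gamma>0$ so that $0$ is the only eigenvalue of $q_\Sigma$ in $[-2\gamma,2\gamma]$. For $s$ in a small closed ball $U$ around $0$, the form $q_s$ is elliptic and has exactly four eigenvalues in $(-\gamma,\gamma)$ and none at $\pm\gamma$. Let $P_s$ be the spectral projection for these four eigenvalues. For a basis $u_1,\dots,u_4$ of $E$, define the symmetric matrix
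\[
\Phi(s)_{ij} = q_s(P_su_i,P_su_j).
\]
Since $E$ is the kernel of $q_0$, we have $\Phi(0)=0$ and $d\Phi_0(s)_{ij} = b_s(u_i,u_j)$. After shrinking $U$, the map $\Phi$ is a diffeomorphism of $U$ onto a neighborhood of $0$.

Exhaust $\Sigma$ by smooth compact connected domains $\Omega_k$ whose interiors contain the supports of the perturbations. Embed $\Omega_k$ in $S^2$, and extend the metric and the weight smoothly. Let $\chi_k \geq 0$ be a smooth function on $S^2$ that vanishes exactly on $\Omega_k$. Define $q_{k,s}$ on $S^2$ by the same formula as $q_s$, with the additional potential $m_k\chi_k$.

For fixed $k$, as $m_k\to\infty$, the eigenvalues of $q_{k,s}$ converge to the Dirichlet eigenvalues of $q_s$ on $\Omega_k$. As $k\to\infty$, these in turn converge to the eigenvalues of $q_s$ on $\Sigma$. In both limits, eigenfunctions subconverge in $L^2$. These facts follow from the min-max principle and the compact embedding of the form domains. They also hold along convergent sequences of parameters $s$, and so the convergence of eigenvalues and spectral projections is uniform on $U$.

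Choose $m_k\to\infty$ sufficiently fast. For large $k$ and all $s \in U$, the form $q_{k,s}$ then has exactly four eigenvalues in $(-\gamma,\gamma)$, and it has as many eigenvalues below this interval as $q_\Sigma$ does. Let $P_{k,s}$ be the projection for the four eigenvalues, and extend $u_i|_{\Omega_k}$ by zero to $S^2$. The functions $P_{k,s}u_i$ form a basis of the range of $P_{k,s}$, and the continuous maps
\[
\Phi_k(s)_{ij} = q_{k,s}(P_{k,s}u_i,P_{k,s}u_j)
\]
converge uniformly to $\Phi$ on $U$. By degree theory, for large $k$ there is $s \in U$ with $\Phi_k(s)=0$. For this $s$, all four eigenvalues vanish, and $q_{k,s}$ is the required form.
\end{proof}

\end{document}
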